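\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem*{mcoro}{Corollary}
\newtheorem*{ptheorem}{Théorème Principal}
\newtheorem*{pcoro}{Corollaire}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\GG}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bG}{\overline G}
\newcommand{\bM}{\overline M}
\newcommand{\hM}{\widehat M}
\newcommand{\dM}{\partial_\Delta M}

\title[The Martin boundary of rank one manifolds]{Discretization along subgroups and the Martin boundary of rank one manifolds}
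\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\textbf{Discrétisation le long de sous-groupes et bord de Martin en rang un}

Le bord de Martin du revêtement universel d'une variété compacte de courbure négative ou nulle et de rang un est-il sa sphère à l'infini? Nous répondons par la négative en toute dimension au moins égale à trois. La réponse est positive lorsque les plats sont isolés, ce qui fournit un critère topologique complet en dimension trois.

\medskip

Is the Martin boundary of the universal cover of a closed nonpositively curved manifold of rank one equal to its sphere at infinity? We show that the answer is no in every dimension at least three. The answer is yes when the flats are isolated, which yields a complete topological criterion in dimension three. Both results come from discretizing Brownian motion along the orbit of a subgroup.
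\end{abstract}

\maketitle

\section{Version française abrégée}

Soit $S=M/\GG$ une variété compacte de courbure négative ou nulle et de rang un. Ballmann et Ledrappier \cite{BL1} ont identifié le bord de Poisson de $M$ à la sphère à l'infini. En courbure strictement négative, cette sphère est aussi le bord de Martin \cite{AS}. La question de savoir s'il en va de même en rang un était restée ouverte (voir \cite{BP}).

Nous l'abordons par la discrétisation de Furstenberg, Lyons et Sullivan, effectuée sur l'orbite d'un sous-groupe de $\GG$. La fonction de Green de $M$ devient alors celle d'une marche aléatoire tuée sur ce sous-groupe. Nous appliquons à cette marche le théorème de Kesten dans le cas d'un centralisateur, et celui de Ney et Spitzer dans le cas du réseau d'un plat.

\begin{ptheorem}
Si le centralisateur d'un élément non trivial de $\GG$ n'est pas virtuellement abélien, il n'existe aucune surjection continue équivariante de la sphère à l'infini sur le bord de Martin, et celui-ci contient des points non minimaux. Si $M$ est à plats isolés, les deux compactifications coïncident et tous les points du bord sont minimaux.
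\end{ptheorem}

\begin{pcoro}
En dimension trois et en rang un, les deux compactifications coïncident si et seulement si $\GG$ ne contient pas $F_2\times\Z$.
\end{pcoro}

\section{Introduction}

\subsection{Boundaries of rank one manifolds}

Let $S=M/\GG$ be a closed connected Riemannian manifold of dimension at least $2$ and nonpositive sectional curvature, with universal cover $M$. We assume that it has \textbf{rank one}: some geodesic carries no nonzero parallel Jacobi field orthogonal to it. Then $\GG$ contains a free group $F_2$ (see \cite{B2}), and the Laplacian $\Delta$ of $M$ has a Green function $G$. We fix $o\in M$ and write $|x|=\dist(o,x)$.

There are two natural compactifications of $M$.
\begin{itemize}
\item The \textbf{geometric compactification} $\bM=M\cup\partial M$ is obtained by adding the sphere at infinity.
\item The \textbf{Martin compactification} is obtained by adding the set $\dM$ of limits of the functions $K(\cdot,y)=G(\cdot,y)/G(o,y)$ as $y$ leaves every compact set.
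\end{itemize}
The points of $\dM$ are positive harmonic functions, on which $\GG$ acts by $(\gamma h)(x)=h(\gamma^{-1}x)/h(\gamma^{-1}o)$. Such a function is \textbf{minimal} if the only positive harmonic functions below it are its multiples. By Martin's theorem, every positive harmonic function with $h(o)=1$ is the barycenter of a probability measure on the minimal points of $\dM$.

In negative curvature the two compactifications coincide and every boundary point is minimal, by Anderson and Schoen \cite{AS} and Ancona \cite{An}. This fails for symmetric spaces of higher rank \cite{GJT}. In rank one, bounded harmonic functions behave as in negative curvature: Ballmann solved the Dirichlet problem on $\partial M$ \cite{B1}, and Ballmann and Ledrappier proved that $\partial M$ is the Poisson boundary \cite{BL1}.

The corresponding problem for the Martin boundary goes back to Yau's list \cite{Y}. R.~Ji \cite{Ji} gave a partial answer, by identifying a generic subset of $\partial M$ with a subset of $\dM$. The relation between the two boundaries is recorded as open in the December 2025 version of \cite[\S 1.5]{BP}.

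\begin{defi}
We say that $M$ has \textbf{isolated flats} if $\GG$ is hyperbolic relative to a finite, possibly empty, family of virtually abelian subgroups of rank at least $2$.
\end{defi}

By Hruska and Kleiner \cite{HK}, this is equivalent to the usual geometric definition. Our result shows that the theorem of Anderson and Schoen does not extend to rank one, and that it does extend to isolated flats.

\begin{mtheorem}
Let $S=M/\GG$ be a closed nonpositively curved manifold of rank one.
\begin{enumerate}
\item Suppose that the centralizer of some nontrivial element of $\GG$ is not virtually abelian. Then there is no continuous $\GG$-equivariant map from $\partial M$ onto $\dM$. Moreover, $\dM$ contains points that are not minimal.
\item Suppose that $M$ has isolated flats. Then the identity of $M$ extends to a homeomorphism from $\bM$ onto $M\cup\dM$, and every point of $\dM$ is minimal.
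\end{enumerate}
\end{mtheorem}

The first case occurs in every dimension $n\geq3$, as we recall in Section \ref{s:three}. In dimension three the two cases are exhaustive.

\begin{mcoro}
For a closed nonpositively curved $3$-manifold of rank one, the following are equivalent:
\begin{enumerate}
\item[(a)] the Martin and geometric compactifications of $M$ coincide;
\item[(b)] $\dM$ and $\partial M$ are equivariantly homeomorphic;
\item[(c)] every point of $\dM$ is minimal;
\item[(d)] $\GG$ contains no subgroup isomorphic to $F_2\times\Z$.
\end{enumerate}
\end{mcoro}

The analogue of part (2) for finitely supported random walks is due to Dussaule, Gekhtman, Gerasimov and Potyagailo \cite{DGGP}, building on \cite{GGPY}. We follow their general plan. Their theorem does not apply here, because the walks that discretize Brownian motion have infinite support.

\subsection{Discretization along a subgroup}

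In \cite{Al}, Alvarez used the discretization of Furstenberg \cite{Fu} and Lyons and Sullivan \cite{LS} to turn a question about leafwise Brownian motion into one that a theorem on random walks could answer. We use the same principle, but we discretize along a subgroup $H\leq\GG$. Brownian motion may leave the orbit $Ho$ forever, so the resulting walk may be killed. We need the details of the construction, in the form given by Ballmann and Ledrappier \cite{BL2}.

Let $V$ be an open ball about $o$, of radius less than $1$, whose $\GG$-translates have disjoint closures. Let $G_V$ be its Green function, and let $F=\{G_V(o,\cdot)\geq1\}$, a compact neighborhood of $o$ in $V$. For $y\in\gamma F$, denote by $\eps_y$ the law of the exit point from $\gamma V$ of Brownian motion started at $y$. Harnack's inequality provides $L>1$ such that $L^{-1}\leq d\eps_y/d\eps_{\gamma o}\leq L$.

Start Brownian motion at $o$ and wait until it leaves $V$. From then on, a \textbf{visit} with label $\gamma\in H$ begins when the path hits $\gamma F$, at a point $y$, and ends when it leaves $\gamma V$, at a point $y'$. Given the path, the visits are \textbf{accepted} independently, each with probability
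\begin{equation}\label{accept}
L^{-1}\frac{d\eps_{\gamma o}}{d\eps_y}(y')\in[L^{-2},1].
\end{equation}
Let $\mu_H(\gamma)$ be the probability that some visit is accepted and that the first one has label $\gamma$. Put $g_H=\sum_{k\geq0}\mu_H^{*k}$.

\begin{theorem}[Lyons-Sullivan, Ballmann-Ledrappier]\label{discr}
The measure $\mu_H$ has mass at most $1$ and charges every element of $H$. The function $g_H$ is finite, and $g_H(\gamma)=L^{-1}G(o,\gamma o)$ for every $\gamma\neq1$ in $H$.
\end{theorem}

\begin{proof}
We include the argument since the orbit is not assumed recurrent. The support is full because the complement of $\bigcup_\gamma\gamma\overline V$ is connected. By \eqref{accept}, given the past up to its beginning, a visit with label $\gamma$ is accepted with probability $L^{-1}$, and its exit point then has law $\eps_{\gamma o}$. So the accepted labels form a killed random walk with law $\mu_H$. Moreover, $\sum_{k\geq1}\mu_H^{*k}(\gamma)$ is $L^{-1}$ times the expected number of visits with label $\gamma$.

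For $x\notin\gamma V$, the value $G(x,\gamma o)$ is the integral of $G(\cdot,\gamma o)$ against the hitting measure of $\gamma F$. For $y\in\partial(\gamma F)$ we have $G(y,\gamma o)=1+\int G(\cdot,\gamma o)\,d\eps_y$. Iterating these two identities shows that $G(x,\gamma o)$ is the expected number of visits with label $\gamma$ from $x$. It remains to integrate against $\eps_o$, which gives $G(o,\gamma o)$ when $\gamma\neq1$.
\end{proof}

We shall apply two classical theorems to $\mu_H$.

\begin{theorem}[Kesten \cite{Ke}]\label{kesten}
Let $\mu$ be a measure of mass at most $1$ and full support on a nonamenable group. Then there is $\varrho<1$ such that $\mu^{*k}(\gamma)\leq\varrho^k$ for all $k$ and $\gamma$.
\end{theorem}

\begin{theorem}[Ney-Spitzer \cite{NS}]\label{ns}
Let $A$ be a lattice in a Euclidean space of dimension at least $2$. Let $\mu$ be a measure with full support on $A$, and put $g=\sum_k\mu^{*k}$ and $\phi(u)=\sum_v\mu(v)e^{\langle u,v\rangle}$. Assume that $\phi(0)<1$ and that $\phi$ is finite on a neighborhood of $\{\phi\leq1\}$. Then $\nabla\phi/|\nabla\phi|$ is a homeomorphism from $\{\phi=1\}$ onto the unit sphere. Call its inverse $\theta\mapsto u(\theta)$. If $|v_n|\to\infty$ and $v_n/|v_n|\to\theta$, then for all $a\in A$,
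$$g(v_n-a)/g(v_n)\longrightarrow e^{\langle u(\theta),a\rangle}.$$
\end{theorem}

In \cite{NS} this is stated for probability measures with nonzero mean. One reduces to that case by multiplying $\mu(v)$ by $e^{\langle u_0,v\rangle}$, where $\phi(u_0)=1$.

\section{Proof of the theorem}

The letters $c$ and $C$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants. We put $\bG=\min(G,1)$.

By the Cheng-Yau gradient estimate, $\log h$ is $C$-Lipschitz for every positive harmonic function $h$ on $M$, and $\log\bG$ is $C$-Lipschitz in each variable. In particular $\bG(x,y)\geq e^{-C\dist(x,y)}$. For fixed $r>0$, $\bG(x,y)$ is comparable to the probability of hitting $B(y,r)$ from $x$. Optional stopping then gives
\begin{equation}\label{easy}
\bG(x,y)\bG(y,y')\leq C\,\bG(x,y'),\qquad \bG(x,y)h(y)\leq C\,h(x).
\end{equation}

\subsection{Long detours are unlikely}

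Given a Brownian path, let $Y_0$ be its starting point and let $Y_{k+1}$ be the first point after $Y_k$ at distance $1$ from $Y_k$.

\begin{lemma}\label{escape}
For all $x\in M$ and $\ell,R\geq0$,
$$\PP_x\big(\dist(x,Y_k)\leq R\text{ for some }k\geq\ell\big)\leq Ce^{-c\ell+CR}.$$
Moreover, $\bG(x,y)\leq Ce^{-c\dist(x,y)}$.
\end{lemma}

\begin{proof}
Since $\GG$ is nonamenable, the bottom $\lambda$ of the spectrum of $-\Delta$ is positive \cite{Br}. There is a positive function $\varphi$ with $\Delta\varphi=-\lambda\varphi$ \cite{Su}, and $\log\varphi$ is Lipschitz. The mean exit time from the center of a unit ball is bounded below. So Dynkin's formula gives $\E_x\varphi(Y_1)\leq\kappa\varphi(x)$ with a uniform $\kappa<1$. Hence $\E_x\varphi(Y_k)\leq\kappa^k\varphi(x)$, and the first claim follows from Markov's inequality.

A path that hits $B(y,1)$ has $\dist(Y_k,y)\leq2$ for some $k\geq\dist(x,y)-2$. Therefore $\bG(x,y)\leq C\kappa^{\dist(x,y)}\varphi(x)/\varphi(y)$. We multiply this by the same inequality with $x$ and $y$ exchanged.
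\end{proof}

Let $Z\subset M$ be closed and convex, with nearest point projection $\pi$. We call $Z$ \textbf{contracting} if there is $b>0$ such that the segment $[x,y]$ passes within $b$ of $\pi x$ and of $\pi y$ whenever $\dist(\pi x,\pi y)\geq b$.

\begin{lemma}\label{chain}
Let $Z$ be contracting and $\eta>2b+2$. If $x_0,\dots,x_\ell$ are at distance at least $\eta$ from $Z$ and $\dist(x_i,x_{i+1})\leq1$, then $\dist(\pi x_0,\pi x_\ell)\leq b(1+2\ell/\eta)$.
\end{lemma}

\begin{proof}
Cut the sequence into at most $1+2\ell/\eta$ blocks of at most $\lceil\eta/2\rceil$ steps. The segment joining the ends of a block has length less than $\eta-b$, so it stays at distance more than $b$ from $Z$. The projections of its ends are therefore less than $b$ apart.
\end{proof}

The next estimate is proved by induction on scales, in the spirit of \cite{GL} and \cite{CDG}.

\begin{lemma}\label{axis}
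Let $\sigma:\R\to M$ be a contracting geodesic and let $P\subset M$ have bounded projection on $\sigma$. Let $h$ be a limit point of $K(\cdot,\sigma(t))$ as $t\to+\infty$. Then for all $x\in P$ with $|x|$ large,
$$h(x)\leq\exp\big(C|x|^{4/5}\big)\,G(o,x).$$
\end{lemma}

\begin{proof}
Put $r=|x|$ and consider $t\geq r^{4/5}$. Let $s=t^{2/3}$ and let $\Omega_t$ be the closed ball of radius $3s$ about $\sigma(t)$. For large $r$ it is disjoint from $\Omega_{2t}$, $B(o,2)$ and $B(x,2)$. Put $m(t)=\max_{y\in\Omega_t}K(x,y)$.

Suppose that a Brownian path goes from $y\in\Omega_{2t}$ to $\overline B(x,1)$ and avoids $\Omega_t$. Then there is a string of consecutive points $Y_k$ that project into $\sigma([t-s,t+s])$, with extreme projections at least $2s-2$ apart. These points are at distance at least $2s$ from $\sigma$. By Lemma \ref{chain}, there are at least $cs^2$ of them. By Lemma \ref{escape}, and since $r\leq t^{5/4}$, such paths have probability at most
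$$C\exp\big(-ct^{4/3}+C(t+r)\big)\leq\exp(-c't^{4/3}).$$

Now stop the path from $y$ when it hits $\Omega_t\cup\overline B(x,1)$. Outside $B(x,1)$, the function $G(x,\cdot)$ is bounded, harmonic, and tends to $0$ at infinity. On $\Omega_t$ it is at most $m(t)G(o,\cdot)$, and $G(o,\cdot)$ is superharmonic. Thus
$$G(x,y)\leq m(t)G(o,y)+C\exp(-c't^{4/3}).$$
Since $G(o,y)\geq e^{-Ct}$, we get $m(2t)\leq m(t)+\exp(-ct^{4/3})$.

Every large $t$ can be written $2^jt_0$ with $r^{4/5}\leq t_0\leq2r^{4/5}$. The Lipschitz bound gives $m(t_0)\leq e^{Ct_0}G(o,x)$. The errors add up to at most $C\exp(-cr^{16/15})$, which is less than $G(o,x)$. This bounds $K(x,\sigma(t))$ as required, uniformly in large $t$.
\end{proof}

\subsection{A large centralizer separates the two boundaries}

Suppose that the centralizer of $z\neq1$ is not virtually abelian. Amenable subgroups of $\GG$ are virtually abelian \cite{AB}. So this centralizer has a finitely generated nonamenable subgroup $H$ containing $z$. Fix a finite symmetric generating set of $H$, with word length $\|\cdot\|$. There is $\beta>0$ such that the ball of radius $k$ in $H$ has at least $e^{\beta k}$ elements for every integer $k\geq0$.

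Discretization limits the number of points through which a path can travel efficiently.

\begin{lemma}\label{bridge}
For $\gamma\neq1$ in $H$, we have $(g_H*g_H)(\gamma)\leq C\,|\gamma o|\,g_H(\gamma)$.
\end{lemma}

\begin{proof}
By Theorem \ref{kesten}, for every $N$,
$$(g_H*g_H)(\gamma)=\sum_{k\geq0}(k+1)\mu_H^{*k}(\gamma)\leq(N+1)g_H(\gamma)+\sum_{k>N}(k+1)\varrho^k.$$
By Theorem \ref{discr}, $g_H(\gamma)\geq ce^{-C|\gamma o|}$. It suffices to take for $N$ a large multiple of $|\gamma o|$.
\end{proof}

Since $S$ has rank one, some $\alpha\in\GG$ translates a geodesic $\sigma$ that bounds no flat half-plane. We use three properties of $\sigma$, oriented in the direction of translation:
\begin{itemize}
\item it is contracting \cite[Theorem 5.4 and \S3]{BF};
\item each of its endpoints is joined by a geodesic to every other point of $\partial M$ \cite[\S III.3]{B2};
\item $\alpha^n\zeta\to\sigma(+\infty)$ for every $\zeta\neq\sigma(-\infty)$ in $\partial M$ \cite[\S III.3]{B2}.
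\end{itemize}

\begin{lemma}\label{bounded}
The orbit $Ho$ has bounded projection on $\sigma$.
\end{lemma}

\begin{proof}
The union of the lines parallel to an axis of $z$ is a closed convex $H$-invariant set $P=P_0\times\R$. The factor $P_0$ is unbounded because $H$ has exponential growth. So every point of $\partial P$ is at angular distance at most $\pi/2$ from some other point, and $\sigma(\pm\infty)\notin\partial P$.

Suppose that points $x_n\in P$ had projections tending to infinity on $\sigma$. The segments $[x_0,x_n]\subset P$ would pass within $b$ of these projections, and an endpoint of $\sigma$ would lie in $\partial P$. Hence $P$ has bounded projection. So does $Ho$, which lies at bounded distance from $P$.
\end{proof}

\begin{proposition}\label{nomap}
There is no continuous equivariant surjection $\Phi:\partial M\to\dM$.
\end{proposition}

\begin{proof}
Assume that $\Phi$ exists. The limit points of $K(\cdot,\alpha^n\sigma(0))$, as $n\to+\infty$, form a nonempty closed $\alpha$-invariant set. Its preimage by $\Phi$ has the same properties, so it contains an endpoint $\zeta$ of $\sigma$. Put $h=\Phi(\zeta)$. By \eqref{easy} and Lemmas \ref{axis} and \ref{bounded},
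\begin{equation}\label{hG}
G(o,\gamma o)=h(\gamma o)\exp\big(O(|\gamma o|^{4/5})\big)\qquad\text{as }\gamma\to\infty\text{ in }H.
\end{equation}

The point $\xi=\lim z^no\in\partial M$ is fixed by $H$. Hence $h_0=\Phi(\xi)$ is fixed by $H$, and $\chi(\gamma)=h_0(\gamma o)$ is a homomorphism from $H$ to $\R_{>0}$. Put $w(\gamma)=h(\gamma o)/\chi(\gamma)$.

Consider $\gamma=fz^{-n}$ with $f\in H$, and let $n\to\infty$ with $\|f\|/n\to0$. The point $\gamma^{-1}o$ is within $C\|f\|$ of $z^no$, and $|z^no|\geq cn$. So $\gamma^{-1}o\to\xi$. By Lemma \ref{bounded} and contraction, the ray from $\gamma o$ to $\zeta$ passes at bounded distance from $o$. Equivalently, the ray from $o$ to $\gamma^{-1}\zeta$ passes at bounded distance from $\gamma^{-1}o$. Therefore $\gamma^{-1}\zeta\to\xi$, and the continuity of $\Phi$ gives $\gamma^{-1}h\to h_0$. This means that
$$w(\gamma s)/w(\gamma)\longrightarrow1\qquad\text{for every }s\in H.$$

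In particular $w(z^{-n})=e^{o(n)}$. Moreover, there is $\delta>0$ such that for all large $n$, all $\|f\|\leq\delta n$ and every generator $s$,
$$w(fsz^{-n})\geq e^{-\beta/4}w(fz^{-n})\qquad\text{and}\qquad |fz^{-n}o|\asymp n.$$
Together with \eqref{hG} and Theorem \ref{discr}, this gives, uniformly for $\|f\|\leq\delta n$,
$$g_H(fz^{-n})\geq\chi(f)\chi(z)^{-n}e^{-\beta\delta n/4-o(n)},\qquad g_H(z^{-2n})=\chi(z)^{-2n}e^{o(n)}.$$
Since $z$ is central in $H$, we obtain
$$(g_H*g_H)(z^{-2n})\geq\sum_{\|f\|\leq\delta n}g_H(fz^{-n})\,g_H(f^{-1}z^{-n})\geq e^{\beta\delta n/2-o(n)}\,g_H(z^{-2n}).$$
This contradicts Lemma \ref{bridge}.
\end{proof}

The following statement completes part (1) of the main theorem. The invariant mean in its proof is that of \cite[\S5]{LS}.

\begin{proposition}\label{nonmin}
No limit point of $K(\cdot,z^no)$, as $n\to\infty$, is minimal.
\end{proposition}

\begin{proof}
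Let $h$ be a limit point and let $\gamma\in H$. Since $\dist(\gamma z^no,z^no)=|\gamma o|$, the Lipschitz bound gives $\gamma h\leq e^{C|\gamma o|}h$. Assume that $h$ is minimal. Then $\gamma h=h$ for all $\gamma\in H$. So the operator $\Delta^h=\Delta+2\langle\nabla\log h,\nabla\cdot\rangle$ commutes with $H$. By minimality, its bounded harmonic functions are constant. Its drift is bounded, so its semigroup $P_t$ preserves the constants.

Using a Borel fundamental domain for $H$, regard $f\in\ell^\infty(H)$ as a function on $M$. Let $m(f)$ be the weak-$*$ limit of $T^{-1}\int_0^TP_tf\,dt$ along a fixed nonprincipal ultrafilter on the positive integers. It is bounded and satisfies $\Delta^hm(f)=0$, so it is constant. Thus $m$ is an invariant mean on $H$, a contradiction.
\end{proof}

\subsection{Isolated flats and Ancona's inequality}

Assume now that $M$ has isolated flats. By \cite{HK}, each conjugate of a peripheral subgroup has a finite index subgroup $A\simeq\Z^d$, $d\geq2$, that acts cocompactly by translations on a $d$-flat $E$. Let $\hM$ be the compactification of $M$ by the Bowditch boundary of $\GG$. We use the following known facts.

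\begin{enumerate}
\item[(R1)] The space $\hM$ is compact and metrizable. It is obtained from $\bM$ by collapsing each sphere $\partial E$ to a point, called \textbf{parabolic} \cite{Tr}.
\item[(R2)] If $\gamma_io\to p$ and $\gamma_i^{-1}o\to p'$, with $p,p'\in\partial\hM$, then $\gamma_i\to p$ locally uniformly on $\hM\setminus\{p'\}$. Every nonparabolic $\xi\in\partial\hM$ is \textbf{conical}: there are $\gamma_i\in\GG$ and $p\neq p'$ in $\partial\hM$ such that $\gamma_i^{-1}\xi\to p'$ and $\gamma_i^{-1}x\to p$ for all $x\in M$ \cite{Bo}, \cite{Ge}.
\item[(R3)] For small $\tau>0$, let $\rho$ be the distance on $M$ with length element $e^{-\tau|x|}ds$. Any two disjoint compact subsets of $\hM$ meet $M$ in sets at positive $\rho$-distance. This is Gerasimov's theorem on the Floyd map \cite{Ge}, transported to $M$ by the orbit quasi-isometry.
\end{enumerate}

The next proof adapts the argument of \cite{GGPY} to Brownian motion.

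\begin{proposition}\label{ancona}
Let $U,U'$ be disjoint compact subsets of $\hM$. Then for $x\in U\cap M$ and $y\in U'\cap M$,
$$\bG(x,y)\asymp\bG(x,o)\,\bG(o,y),$$
with constants depending only on $U$ and $U'$.
\end{proposition}

\begin{proof}
By \eqref{easy} we only need the upper bound, and by the Lipschitz bound we may assume $|x|,|y|\geq1$. Choose $\delta>0$ with $\rho(U\cap M,U'\cap M)\geq2\delta$. Put $\eps(r)=e^{-\tau r/2}$, and let $r$ be large.

Let $r<|x|\leq2r$. Stop Brownian motion from $x$ when it hits $\overline B(o,r)$ or reaches $\rho$-distance $\eps(r)$ from $x$. We claim that the second alternative has probability at most $e^{-r^2}$. Let $N_j$ be the number of indices $k$ with $j\leq|Y_k|<j+1$. The second alternative forces $\sum_{j\geq\lfloor r\rfloor}N_je^{-\tau j}\geq c\,\eps(r)$. So $N_j>e^{\tau j/4}$ for some $j\geq\lfloor r\rfloor$. By Lemma \ref{escape}, this has probability at most
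$$\sum_{j\geq\lfloor r\rfloor}C\exp\big(-ce^{\tau j/4}+Cj\big)\leq e^{-r^2}.$$

Put $Q(x,y)=G(x,y)/(G(x,o)G(o,y))$. Suppose also that $1\leq|y|\leq2r$ and $\rho(x,y)\geq\delta+\eps(r)$. Until it is stopped, the path stays at distance at least $\delta$ from $y$, where $G(\cdot,y)$ is bounded by a constant depending on $\delta$. Optional stopping and the superharmonicity of $G(\cdot,o)$ give
$$Q(x,y)\leq\sup\{Q(x',y):\ |x'|=r,\ \rho(x,x')\leq\eps(r)\}+Ce^{-r^2+Cr}.$$

Let $\Theta(r,t)$ be the supremum of $Q(x,y)$ over $1\leq|x|,|y|\leq r$ and $\rho(x,y)\geq t$. Applying the last inequality in each variable, we get for $t\geq\delta$
$$\Theta(2r,t+2\eps(r))\leq\Theta(r,t)+e^{-r}.$$
Choose $r_0$ large, with $\sum_{j\geq0}2\eps(2^jr_0)\leq\delta$. Then $\Theta(2^jr_0,2\delta)\leq\Theta(r_0,\delta)+1<\infty$ for all $j$.
\end{proof}

We say that $h\in\dM$ \textbf{lies over} $\xi\in\partial\hM$ if $h=\lim K(\cdot,y_n)$ for some sequence $y_n\to\xi$.

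\begin{lemma}\label{support}
Every $h\in\dM$ lies over a unique point $q(h)$, and $q$ is continuous. The measure on minimal points that represents $h$ is carried by $q^{-1}(q(h))$.
\end{lemma}

\begin{proof}
If $h$ lies over $\xi$, then Proposition \ref{ancona} gives $h\leq C\,\bG(o,\cdot)$ outside any given neighborhood of $\xi$. No positive harmonic function satisfies such a bound on all of $M$, by the maximum principle. So $\xi$ is unique, and continuity follows by a diagonal argument.

Let $\nu$ represent $h$, and let $W\subset\partial\hM\setminus\{q(h)\}$ be compact. Put $h_W=\int_{q^{-1}(W)}h'\,d\nu(h')$. Choose disjoint compact neighborhoods $U$ of $q(h)$ and $U'$ of $W$. Proposition \ref{ancona} gives $h_W\leq C\,\bG(o,\cdot)$ on $U\cap M$. Outside $U$ we have $h_W\leq h\leq C\,\bG(o,\cdot)$. Therefore $h_W=0$.
\end{proof}

\subsection{The discretized walk on a flat}

Fix a flat $E$ as above, with projection $\pi$ and parabolic point $p$. We regard its group $A$ as a lattice in the Euclidean space of translations of $E$, and we identify $\partial E$ with the unit sphere.

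Let $E_0\subset E$ be compact with $AE_0=E$, and let $D$ be the closure of $\pi^{-1}(E_0)$ in $\hM$. The limit points of $\pi^{-1}(E_0)$ in $\partial M$ are ends of rays orthogonal to $E$. They do not belong to $\partial E$, so $p\notin D$. Fix a compact neighborhood $D'$ of $p$ disjoint from $D$.

\begin{lemma}\label{flat}
The flat $E$ is contracting.
\end{lemma}

\begin{proof}
Let $x,y\in M$. After a translation, we may assume $\pi x\in E_0$. By (R2), $aD\subset D'$ for all but finitely many $a\in A$. So $y\in D'$ as soon as $\dist(\pi x,\pi y)$ is large. Then $\rho(x,y)$ is bounded below by (R3). A geodesic segment at distance $R$ from $o$ has $\rho$-length at most $(4R+2/\tau)e^{-\tau R}$. Hence $[x,y]$ passes at bounded distance from $o$, and so from $\pi x$. The same holds for $\pi y$ by symmetry.
\end{proof}

To use Theorem \ref{ns}, we need $\mu_A$ to decay strictly faster than its Green function in every direction.

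\begin{proposition}\label{gap}
For all $v\neq0$ in $A$, we have $\mu_A(v)\leq Ce^{-c|v|}g_A(v)$.
\end{proposition}

\begin{proof}
We may assume that $|v|$ is large. Let $\omega_t$ be Brownian motion from $o$, let $T$ be its hitting time of $vF$, and put $\psi(x)=\PP_x(T<\infty)$. Then $\psi(o)\asymp g_A(v)$. Let $N_t$ count the visits with labels in $A\setminus\{v\}$ begun by time $t$. If the first accepted visit has label $v$, then $T<\infty$ and the first $N_T$ visits are rejected. With $\kappa=1-L^{-2}$, the lower bound in \eqref{accept} gives
\begin{equation}\label{reject}
\mu_A(v)\leq\E\big[\kappa^{N_T};\,T<\infty\big].
\end{equation}

Let $\ell$ be the number of points $Y_k$ met before $T$. By Lemma \ref{escape} and the bound $\psi(o)\geq ce^{-C|v|}$, there is a constant $\Lambda$ such that
\begin{equation}\label{long}
\PP(T<\infty,\ \ell>\Lambda|v|)\leq e^{-|v|}\psi(o).
\end{equation}
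Fix $\eta>\max(4b\Lambda,2b+2)$, where $b$ is the contraction constant of $E$. Then fix $R$ such that $B(x,R-1)$ contains two of the balls $aV$, $a\in A$, whenever $\dist(x,E)\leq\eta$. These choices do not depend on $v$.

Let $T'\leq T$ be the hitting time of $\overline B(vo,R+2)$. We define successive \textbf{rounds}. A round begins at the first time, not earlier than the end of the previous round and earlier than $T'$, at which the path is within $\eta$ of $E$. It ends when the path reaches distance $R$ from the point where it began. In particular it ends before $T$. Let $m$ be the number of rounds.

\emph{A short path makes many rounds.} During a round the projection on $E$ moves by at most $R$. In each of the at most $m+1$ remaining intervals of $[0,T']$, the path stays at distance at least $\eta$ from $E$. By Lemma \ref{chain}, an interval containing $\ell'$ of the points $Y_k$ moves the projection by at most $b(1+2\ell'/\eta)+4$. On the event $T<\infty$, we thus have
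$$|v|-R-2\leq(m+1)(R+b+4)+2b\ell/\eta.$$
If $\ell\leq\Lambda|v|$, it follows that $m\geq c|v|$.

\emph{Each round costs a fixed factor.} Up to time $T$, the process $X_t=\kappa^{N_t}\psi(\omega_t)$ is a bounded supermartingale. Consider a round beginning at $x$. With probability bounded below, the path hits two different sets $aF$ before the round ends, and then a new visit has begun. The function $\psi$ is harmonic on $B(x,R+1)$. So its value at the end of the round has mean $\psi(x)$, and is at least $c\psi(x)$ by Harnack's inequality.

Consequently there is $\kappa'<1$, independent of $v$, such that each round multiplies the conditional expectation of $X$ by at most $\kappa'$. By the strong Markov property,
$$\E\big[\kappa^{N_T};\,T<\infty,\ m\geq j\big]\leq(\kappa')^j\psi(o).$$
Taking $j=\lfloor c|v|\rfloor$ and using \eqref{reject} and \eqref{long}, we obtain the proposition.
\end{proof}

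\begin{lemma}\label{ratio}
The measure $\mu_A$ satisfies the hypotheses of Theorem \ref{ns}. Hence, if $|v_n|\to\infty$ and $v_n/|v_n|\to\theta$, then $K(ao,v_no)\to e^{\langle u(\theta),a\rangle}$ for all $a\in A$.
\end{lemma}

\begin{proof}
By Lemma \ref{escape}, $g_A$ is summable, so $\phi(0)<1$. Suppose that $\phi(u)\leq1$. Then $e^{\langle u,v\rangle}g_A(v)$ is the Green function of a measure of mass at most $1$, so it is at most $g_A(0)$. Proposition \ref{gap} gives $\mu_A(v)e^{\langle u,v\rangle}\leq Ce^{-c|v|}$. Thus $\phi$ is finite near $u$. Finally, $K(ao,v_no)=g_A(v_n-a)/g_A(v_n)$ for large $n$, by Theorem \ref{discr}.
\end{proof}

\subsection{Identification of the Martin boundary}

Two points of $\dM$ are equal as soon as they are comparable and one of them is minimal. We use this remark for both kinds of points of $\partial\hM$.

\begin{lemma}\label{conical}
Exactly one point of $\dM$ lies over a conical point $\xi$, and it is minimal.
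\end{lemma}

\begin{proof}
Take $\gamma_i$, $p$ and $p'$ as in (R2), and disjoint compact neighborhoods $U$ of $p$ and $U'$ of $p'$. Let $h=\lim K(\cdot,y_n)$ with $y_n\to\xi$, and let $x\in M$. For large $i$, the points $\gamma_i^{-1}x$ and $\gamma_i^{-1}o$ lie in $U$, and $\gamma_i^{-1}\xi$ lies in the interior of $U'$. For such an $i$, Proposition \ref{ancona} and the limit $n\to\infty$ give
$$h(x)\asymp\bG(x,\gamma_io)/\bG(o,\gamma_io).$$
The constants do not depend on $h$, $x$ or $i$. So all functions lying over $\xi$ are comparable. One of them is minimal by Lemma \ref{support}.
\end{proof}

\begin{lemma}\label{parabolic}
Let $E$ and $p$ be as above. The points of $\dM$ lying over $p$ are pairwise distinct minimal functions $h_\theta$, indexed by $\theta\in\partial E$. If $y_n\to\theta$ in $\bM$, then $K(\cdot,y_n)\to h_\theta$.
\end{lemma}

\begin{proof}
Let $y_n\to p$ in $\hM$, and choose $v_n\in A$ with $\pi y_n\in v_nE_0$. Then $|v_n|\to\infty$, since no $aD$ contains $p$. Passing to a subsequence, assume that $v_n/|v_n|\to\theta$ and $K(\cdot,y_n)\to h$. By Lemma \ref{flat}, the segment $[o,y_n]$ passes at bounded distance from $v_no$. So $y_n\to\theta$ in $\bM$.

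We apply Proposition \ref{ancona} twice to the pair $D,D'$. First, for $a\in A$ and large $n$, we have $v_n^{-1}y_n\in D$ and $v_n^{-1}ao\in D'$. Hence $\bG(ao,y_n)\asymp\bG(ao,v_no)\bG(v_no,y_n)$. By Lemma \ref{ratio},
\begin{equation}\label{onflat}
h(ao)\asymp e^{\langle u(\theta),a\rangle}.
\end{equation}
Second, for $x\in aD\cap M$ and large $n$, we have $a^{-1}x\in D$ and $a^{-1}y_n\in D'$. Hence
\begin{equation}\label{offflat}
h(x)\asymp\bG(x,ao)\,h(ao).
\end{equation}
All these constants depend only on $D$ and $D'$. By \eqref{onflat}, the direction $\theta=\theta(h)$ is determined by $h$ and depends continuously on it. By \eqref{offflat}, two functions with the same direction are comparable.

Let $\nu$ represent $h$. By Lemma \ref{support} it is carried by $q^{-1}(p)$. So \eqref{onflat} gives
$$\int e^{\langle u(\theta(h'))-u(\theta),\,a\rangle}\,d\nu(h')\leq C\qquad\text{for all }a\in A.$$
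Let $a$ run through the positive and negative multiples of each vector in a basis of $A$. By Fatou's lemma, $\theta(h')=\theta$ for $\nu$-almost every $h'$. Thus some minimal function has direction $\theta$, and it is the only point of $q^{-1}(p)$ with this direction. We call it $h_\theta$. The last assertion follows by applying the above to subsequences.
\end{proof}

We can now prove part (2) of the main theorem. By (R1) and Lemmas \ref{conical} and \ref{parabolic}, $K(\cdot,y)$ converges to a minimal function as $y$ tends to any point of $\partial M$. Distinct points give distinct limits, by Lemmas \ref{support} and \ref{parabolic}. So the identity of $M$ extends to a continuous injection of the compact space $\bM$ into $M\cup\dM$. Its image is closed and dense, so it is a homeomorphism. \qed

\section{Manifolds of dimension three, and examples}

Let $S$ be a closed nonpositively curved $3$-manifold of rank one. It is aspherical, and $\GG$ is not virtually solvable. By geometrization (see \cite{AFW}), a finite cover of $S$ splits along tori into pieces that are hyperbolic or Seifert fibered over a hyperbolic orbifold. Passing to this cover changes neither compactification.

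Suppose that $\GG$ contains no $F_2\times\Z$. Then there is no Seifert piece. By Dahmani's combination theorem \cite{Da}, the fundamental group is hyperbolic relative to the groups of the splitting tori. Part (2) of the main theorem gives (a), (b) and (c). If $\GG$ contains $F_2\times\Z$, then part (1) shows that all three fail. This proves the corollary. In particular, in dimension three the answer depends only on the topology of $S$, and not on the nonpositively curved metric.

The counterexamples are not special to this dimension.

\begin{theorem}
For every $n\geq3$, there is a closed nonpositively curved $n$-manifold of rank one such that $\dM$ is not equivariantly homeomorphic to $\partial M$ and contains points that are not minimal.
\end{theorem}

\begin{proof}
We use a standard gluing; compare \cite{Le}. Start with a noncompact hyperbolic $n$-manifold of finite volume whose cusp sections are tori. On each section, choose linear coordinates in which the given flat metric is $\sum dx_i^2$ and a cubical flat metric is $\sum a_i^2dx_i^2$, with $a_i>0$.

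Replace the metric of the cusp by $dt^2+\sum f_i(t)^2dx_i^2$. Here $f_i$ is smooth, positive, convex and nonincreasing. It equals $e^{-t}$ near $t=0$ and $\epsilon a_i$ for large $t$, which is possible when $\epsilon$ is small. The curvature operator is diagonal, with entries $-f_i''/f_i$ and $-f_i'f_j'/(f_if_j)$. So the curvature is nonpositive, and the ends are products over cubical tori.

Cut each end and cap it with $\Sigma\times\mathbb T^{n-2}$, where $\Sigma$ is a nonpositively curved one-holed torus that is a flat cylinder of the right circumference near its boundary. The resulting closed manifold has rank one, since its curvature is negative at some point. Its fundamental group contains $\pi_1(\Sigma)\times\Z^{n-2}$. So part (1) of the main theorem applies.
\end{proof}

We have not described $\dM$ in the first case of the main theorem. Nor do we know whether the two cases are exhaustive in dimension at least four. The latter is a purely geometric question: it asks whether $M$ must have isolated flats when the centralizers of all nontrivial elements of $\GG$ are virtually abelian.

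\end{document}
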